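# Properly embedded bordered Riemann surfaces in Stein and 1-convex surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Drinovec Drnovšek and Forstnerič approximated holomorphic maps from a bordered Riemann surface into an $(n-1)$-convex space of dimension $n$ by proper holomorphic maps. Their method gives embeddings only for $n\ge3$. We settle the remaining case $n=2$. The proper maps can be chosen complete and with only finitely many singular points, and they can be chosen to be embeddings if the initial map is one. The complex structure of the source does not change. In particular, every Stein surface contains a properly embedded holomorphic disc, and every bordered Riemann surface whose closure embeds in $\mathbb C^2$ embeds properly and completely in every Stein surface. This answers a question of Alarcón and Globevnik.

## 1. Introduction

A *bordered Riemann surface* is a connected, relatively compact domain $D$ with smooth boundary $bD$ in an open Riemann surface. Complex spaces are reduced and paracompact. Jets, immersions and Riemannian metrics on them are understood in local embeddings.

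Let $X$ be an irreducible complex space of dimension $n\ge2$ with a smooth exhaustion function $\rho$ that is $(n-1)$-convex on $X_c=\{\rho>c\}$. Let $f:\overline D\to X$ be a $\mathcal C^2$ map, holomorphic in $D$, with $f(D)\not\subset X_{\rm sing}$ and $f(bD)\subset X_c$. Drinovec Drnovšek and Forstnerič [DF07, Theorem 1.1] proved that $f$ can be approximated, with jet interpolation, by proper holomorphic maps $D\to X$. If $f(\overline D)\subset X_{\rm reg}$ and $n\ge3$, these can be chosen to be embeddings. For $n=2$, each step of their construction may create double points, and small perturbations cannot remove these.

To my knowledge, the best previous results in dimension two are the following.

* **Prescribed complex structure.** Forstnerič and Wold [FW], building on [GS, W1, W2], approximated embeddings $\overline D\hookrightarrow\mathbb C^2$ by proper embeddings $D\hookrightarrow\mathbb C^2$. There are related results for special targets such as $\mathbb C\times\mathbb C^*$ [R]. For the ball of $\mathbb C^2$, Alarcón and Forstnerič [AF13] obtained complete proper *immersions* of every $D$.
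* **Discs, or uncontrolled complex structure.** Every pseudoconvex *Runge* domain in $\mathbb C^2$ contains properly embedded discs [FGS]. Complete properly embedded curves of any topological type exist in the ball [AGL, AG] and in pseudoconvex Runge domains [AF24a]. See [AF24b] for Runge domains in manifolds with the density property.
* **Arbitrary Stein surfaces.** These contain complete properly embedded curves, with no control even of the topology [AF24b].

Alarcón and Globevnik asked whether a bordered Riemann surface whose closure embeds in $\mathbb C^2$ admits a complete bounded holomorphic embedding in $\mathbb C^2$ [AG, Problem 1.5]. The problem is recorded as open in [AF24a].

The following theorem has the hypotheses of [DF07, Theorem 1.1] for $n=2$. Conclusions (a)–(c) are what we add.

**Theorem 1.** *Let $X$ be an irreducible complex space of dimension two with a smooth exhaustion function $\rho$ that is strongly plurisubharmonic on $X_c=\{\rho>c\}$. Let $\mathfrak g$ be any Riemannian metric on $X$. Let $D$ be a bordered Riemann surface and $f:\overline D\to X$ a $\mathcal C^2$ map, holomorphic in $D$, with $f(D)\not\subset X_{\rm sing}$ and $f(bD)\subset X_c$. Let $\Lambda_0\subset D$ be finite and $k\ge1$.*

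*Then $f$ can be approximated, uniformly on compact subsets of $D$, by proper holomorphic maps $g:D\to X$ that are homotopic to $f|_D$, have the same $k$-jets as $f$ on $\Lambda_0$, and satisfy:*

* *(a) $g$ has only finitely many multiple points and branch points;*
* *(b) if $f$ is an embedding of $\overline D$, then $g$ is an embedding;*
* *(c) $g$ is complete: it maps every divergent path in $D$ to a path of infinite $\mathfrak g$-length.*

The assumption in (b) cannot be dropped, since transverse double points persist under approximation.

**Corollary 2.** *Let $X$ be a connected Stein manifold of dimension two with a Riemannian metric, for example any pseudoconvex domain in $\mathbb C^2$.*

1. *Through every point of $X$ and in every direction there passes a complete, properly embedded holomorphic disc.*
2. *If $\overline D$ has a smooth embedding into $\mathbb C^2$ that is holomorphic in $D$, then $D$ has a complete proper holomorphic embedding into $X$.*

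Indeed, shrink the embedded surface into a chart of $X$ and apply Theorem 1 with $c<\min\rho$. Taking $X$ to be the ball answers [AG, Problem 1.5] affirmatively. Part 2 applies to all bordered domains in the plane or in a torus, and to hyperelliptic bordered surfaces (see [FW, §1]). We do not address whether *every* $\overline D$ embeds in $\mathbb C^2$.

**Method.** We move the boundary off one small coordinate ball at a time. In that chart we extend the curve across its boundary, using the pole technique of Wold [W1, W2] and a shear argument of Buzzard and Forstnerič [BF]. We cut the extension off before it leaves the chart and glue it to the rest of the curve by biholomorphisms of the *target*, as in [F03]. This creates no double points, but it changes the complex structure slightly. We undo that change exactly, by varying the surface near a boundary point far from the ball. Corrections of moduli and gluing of conformal maps appear in other forms in [GS] and [FW].

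## 2. Quoted results

We write $B_r$ for the closed ball of radius $r$ about $0$ in $\mathbb C^2$, and $K^\circ$ for the interior of $K$. A *Stein compact* is a compact set with a basis of Stein neighbourhoods. Besides classical results and [DF07, Lemma 4.2 and Theorem 5.1], we use the following.

**(T1)** [AF24a, Lemma 1.1]. Let $M$ be a smoothly bounded compact domain, possibly disconnected, in an open Riemann surface, and let $h:M\to\mathbb C^2$ be a holomorphic embedding. Let $K\subset M^\circ$ be compact, with $M^\circ\setminus K$ having no component relatively compact in $M^\circ$. Let $L$ be compact and polynomially convex, with $h(M\setminus K^\circ)\cap L=\emptyset$, and let $R>0$. Then $h$ is a uniform limit on $K$ of holomorphic embeddings $F:M\to\mathbb C^2$ with
$$F(M\setminus K^\circ)\cap L=\emptyset,\qquad F(bM)\cap B_R=\emptyset.$$
Moreover, $F$ can be required to take prescribed distinct values in $\mathbb C^2\setminus L$ at finitely many given points of $M^\circ\setminus K$.

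**(T2)** [FGR]; see [BF, Proposition 1.2]. Let $E\subset\mathbb C^2$ be compact and polynomially convex. Take finitely many disjoint smooth compact arcs, each meeting $E$ exactly in one of its endpoints. Then there are automorphisms of $\mathbb C^2$, arbitrarily close to the identity on $E$, that map each arc into a prescribed neighbourhood of that endpoint.

**(T3)** [F22, Theorem 1.1]. Let $A$ be a compact complex curve with embedded $\mathcal C^2$ boundary in a complex space, having no irreducible component without boundary. Let $L$ be a compact holomorphically convex set such that $A\cap L$ is $\mathcal O(A)$-convex. Then $A\cup L$ is a Stein compact. The boundary of $A$ may meet $L$.

**(T4)** [F16, Theorem 3.2]; for manifolds, [F03, Theorem 4.1]. Suppose that $A_0$, $A_1$, $A_0\cup A_1$ and $C=A_0\cap A_1$ are Stein compacts in a complex space $X$, and that $\overline{A_0\setminus A_1}\cap\overline{A_1\setminus A_0}=\emptyset$. Let $Z\supset X_{\rm sing}$ be a closed subvariety disjoint from $C$, and let $\widetilde C\supset C$ be open. Then $A_0$ and $A_1$ have fixed neighbourhoods with the following property. For every holomorphic $\gamma:\widetilde C\to X$ close enough to the identity, there are biholomorphic maps $\alpha,\beta$ from these neighbourhoods onto open subsets of $X$ such that
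$$\alpha=\beta\circ\gamma\quad\text{near }C.$$
They tend uniformly to the identity as $\gamma$ does. They preserve $Z$ and its complement, and are tangent to the identity along $Z$ to any given order. (The source states $\gamma\circ\alpha=\beta$. Pass to inverses on slightly smaller neighbourhoods.)

**(T5)** [G, AGL]; see [AF24b, Lemma 2.1]. Given $0<r<r'$ and $\ell>0$, there is a compact set $\Gamma\subset\{r<|z|<r'\}\subset\mathbb C^N$ such that $\{|z|\le r\}\cup\Gamma$ is polynomially convex and every path crossing the shell while avoiding $\Gamma$ has length at least $\ell$.

## 3. Admissible maps

From now on the data are as in Theorem 1. Fix a complete distance $d$ on $X$.

The space $X$ is 1-convex. Its maximal compact nowhere discrete subvariety $\mathcal E$ lies in $\{\rho\le c\}$, and contracting the connected components of $\mathcal E$ gives a Stein space [N62]. Put $Z_0=\mathcal E\cup X_{\rm sing}$. By [N60] there is a proper holomorphic map
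$$H:X\to\mathbb C^5$$
that is an immersion on $X\setminus Z_0$ and whose nonempty fibres are points or connected components of $\mathcal E$.

**Lemma 3.** *The map $f$ is a uniform limit of maps $f_0$, holomorphic near $\overline D$ and with the same $k$-jets on $\Lambda_0$, such that $f_0(bD)\cap Z_0=\emptyset$ and the multiple points and branch points of $f_0|_{\overline D}$ form a finite subset of $D$. If $f$ is an embedding, $f_0$ can be chosen to be one.*

*Proof.* By [DF07, Theorem 5.1], a $\mathcal C^2$-small change preserving the jets makes $f$ holomorphic near $\overline D$, with $f(bD)\subset X_{\rm reg}\cap X_c$. This suffices if $f$ is an embedding.

In general, let $\sigma=\Lambda_0\cup f^{-1}(Z_0)$, a finite subset of $D$. Applied on a slightly larger domain $D_1$, [DF07, Lemma 4.2] gives a holomorphic map $F(x,t)$, for $t$ near $0$ in a Euclidean space, with $F(\cdot,0)=f$. All the maps $F(\cdot,t)$ have the same $k$-jets on $\sigma$, and for $x\notin\sigma$ the map $F(x,\cdot)$ is a submersion into $X_{\rm reg}$. Take a holomorphic embedding $(e_1,e_2,e_3)$ of a neighbourhood of $\overline D_1$ into $\mathbb C^3$, and put
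$$f_\lambda(x)=F\Big(x,\lambda_0+\sum_{i=1}^3e_i(x)\lambda_i\Big).$$
For distinct $x,y\notin\sigma$, both $(f_\lambda(x),f_\lambda(y))$ and the 1-jet of $f_\lambda$ at $x$ depend submersively on $\lambda$. Since $\dim_{\mathbb R}(bD\times D_1)=3<4$, Sard's theorem gives arbitrarily small $\lambda$ such that $df_\lambda(x)\ne0$ and $f_\lambda(x)\ne f_\lambda(y)$ whenever $x\in bD$ and $y\in\overline D\setminus\{x\}$. For $y\in\sigma$ this only requires avoiding the finite set $f(\sigma)$.

Let $f_0=f_\lambda$. It has finitely many branch points. The closure of $\{(x,y)\in D\times D:x\ne y,\ f_0(x)=f_0(y)\}$ is a compact analytic subset of the Stein manifold $D\times D$, hence finite. ∎

Choose a nonempty finite set $\Lambda_1\subset D$ containing $\Lambda_0$ and all multiple points and branch points of $f_0$. Put
$$Z=Z_0\cup f_0(\Lambda_1),\qquad \Lambda=\overline D\cap f_0^{-1}(Z).$$
Then $\Lambda$ is a nonempty finite subset of $D$, and $Z=H^{-1}(H(Z))$.

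Let $h$ be a map to $X$ whose domain contains a neighbourhood of $\Lambda$. Call $h$ *good* if $h^{-1}(Z)=\Lambda$, if $h$ has the same $k$-jets as $f_0$ on $\Lambda$, and if $h$ is an injective immersion off $\Lambda$. A holomorphic map that is good on a compact set is good on a neighbourhood of that set.

A good map $h:\overline D\to X$ is *admissible* if $\overline D$ can be realized as a smoothly bounded compact domain in an open Riemann surface $S$ to which $h$ extends holomorphically. The surface $S$ may depend on $h$. The map $f_0$ is admissible.

**Standard charts.** Let $p\in X\setminus Z$. The sets $U=\{|H-H(p)|\le a\}$, $a>0$, form a neighbourhood basis of $p$. Take $a$ so small that $U\cap Z=\emptyset$ and the composition $\Theta$ of $H$ with a suitable affine map $\mathbb C^5\to\mathbb C^2$ is a chart near $U$, with $\Theta(p)=0$. After rescaling, $\Theta(U^\circ)\supset B_8$. For $r\le8$ we identify $B_r$ with $U\cap\{|\Theta|\le r\}$. These balls are $\mathcal O(X)$-convex and disjoint from $Z$.

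## 4. Moving the boundary off a ball

We first need a variant of [W1, Lemma 1] in which the curves may be attached to the compact set. The argument is that of [BF, W1].

**Lemma 4.** *Let $E\subset\mathbb C^2$ be compact and polynomially convex, and let $B$ be a closed ball. Let $\Gamma$ be a finite disjoint union of smooth properly embedded curves. Assume that each is either a copy of $\mathbb R$ disjoint from $E$, or a copy of $[0,\infty)$ that meets $E$ exactly in its endpoint, this endpoint lying outside $B$. Assume also that, outside a compact set, $\Gamma$ is a graph over finitely many disjoint radial rays in the $z_1$-plane. Then there are automorphisms $\Phi$ of $\mathbb C^2$, arbitrarily close to the identity on $E$, with $\Phi(\Gamma)\cap B=\emptyset$.*

*Proof.* Choose $R$ so large that $E\cup B\subset\{|z_1|<R\}$ and $\Gamma\cap\{|z_1|\ge R\}$ is a graph $z_2=w(z_1)$ over a union $\Sigma$ of rays. Then $\Gamma_R=\Gamma\cap\{|z_1|\le R\}$ consists of disjoint compact arcs. Add to $E$ one endpoint of each arc that misses $E$; this preserves polynomial convexity. By (T2) there is an automorphism $\Phi_1$, close to the identity on $E$, with $\Phi_1(\Gamma_R)\cap B=\emptyset$.

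The set $P=\Phi_1^{-1}(B)$ is polynomially convex and misses $\Gamma_R$. It lies in $\{|z_1|,|z_2|<R'\}$ for some $R'>R$. Put $\Sigma'=\Sigma\cap\{|z_1|\le R'\}$.

In each line $z_1=\mathrm{const}$, the complement of $P$ is connected. So over the initial point $z_1$ of each ray there is a path from $w(z_1)$ to $R'$ avoiding $P$. Traverse this path over a very short initial segment of the ray, and then keep the value $R'$. Since $P$ is closed, this defines a continuous function $\tilde w$ on $\Sigma'$ whose graph misses $P$ and which equals $w$ at the initial points.

By Mergelyan's theorem there is a polynomial $q$ close to $0$ on $\{|z_1|\le R\}$ and close to $\tilde w-w$ on $\Sigma'$. Take $\Phi(z)=\Phi_1(z_1,z_2+q(z_1))$. ∎

Let $\Omega\Subset S$ be a bordered Riemann surface. Fix a relatively compact collar $b\Omega\times(-1,1)\subset S$ in which $\Omega$ is given by $s<0$, where $s$ is the second coordinate. Let $\Omega_{(\delta)}$ be the domain obtained by moving the boundary to $s=\delta$. A *$\delta$-perturbation* of $\Omega$ is a smoothly bounded domain $\Omega'$ with $\Omega_{(-\delta)}\subset\Omega'\subset\Omega_{(\delta)}$ that has exactly one boundary curve in each component of the collar.

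**Proposition 5.** *Fix a standard chart and a compact set $Q\subset X$ such that $Q\cap B_3$ is polynomially convex. Suppose that $\Lambda\subset\Omega$, that $h:S\to X$ is holomorphic and good, and that the closed collar misses $\Lambda\cup h^{-1}(Q)$.*

*For all small $\delta,\varepsilon>0$ there are a $\delta$-perturbation $\Omega'$ of $\Omega$, coinciding with $\Omega$ outside $h^{-1}(B_2)$, and a good holomorphic map $h'$ near $\overline\Omega\cup\overline{\Omega'}$ such that*
$$d(h',h)<\varepsilon\ \text{ on }\overline\Omega,\qquad h'(\overline{\Omega'}\setminus\Omega)\cap Q=\emptyset,\qquad h'(b\Omega')\cap B_1=\emptyset.$$

*Proof.* **Step 1: set-up.** We may assume that $S$ is the union of $\Omega$ and the collar. By Sard's theorem there is $r\in(3/2,2)$ such that $I=b\Omega\cap h^{-1}(B_r)$ is a finite disjoint union of closed arcs and circles $I_1,\dots,I_m$. The endpoints of the arcs are mapped to $bB_r$. If $I=\emptyset$, there is nothing to prove.

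Choose an open neighbourhood $I'$ of $I$ in $b\Omega$ and decrease $\delta$ so that $h(\overline{I'}\times[0,\delta])\subset B_2^\circ$. Choose polynomially convex compact sets $L_1,L_2$ with
$$Q\cap B_3\subset L_1^\circ,\qquad L_1\subset L_2^\circ,\qquad L_2\subset B_4,\qquad h^{-1}(L_2)\subset\Omega.$$
Put
$$K=h^{-1}(B_6)\cap\Big(\overline\Omega\cup\big((b\Omega\setminus I')\times[0,\delta]\big)\Big),\qquad C_0=\overline\Omega\cap h^{-1}(B_5\setminus B_4^\circ).$$
The compact set in large parentheses has no relatively compact complementary component in $S$, and $B_6$ is $\mathcal O(X)$-convex. Hence $K$ is $\mathcal O(S)$-convex. Moreover,
$$C_0\cup h^{-1}(L_2)\subset K^\circ,\qquad K\cap(I\times[0,\delta])=I,\qquad I\cap K^\circ=\emptyset.$$

A *curve over $I_j$* will mean the following. If $I_j$ is an arc, it is a smooth embedded arc with the same endpoints, lying otherwise in the interior of $I_j\times[0,\delta]$. If $I_j$ is a circle, it is a smooth essential Jordan curve in $I_j\times(0,\delta)$. Such a curve and $I_j$ together bound a closed disc or annulus.

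In Steps 2 and 3 we find curves $\sigma_j$ over $I_j$, bounding regions $W_j'$, and a holomorphic injective immersion $G$ into $\mathbb C^2$ of a neighbourhood of $K\cup W'$, where $W'=\bigcup W_j'$. They will satisfy
$$G\text{ is as close to }h\text{ on }K\text{ as desired},\qquad G(W')\subset B_2\setminus L_1,\qquad |G|>\tfrac32\ \text{ on each }\sigma_j.\tag{1}$$

**Step 2: sending curves over $I$ out of the ball.** Let $M\subset h^{-1}(B_7^\circ)$ be a smoothly bounded compact neighbourhood of $K\cup(I\times[0,\delta])$. Then $h$ embeds $M$ in $\mathbb C^2$. Choose $a_j$ in the interior of $I_j\times[0,\delta]$. By (T1) there is an embedding $F=(F_1,F_2):M\to\mathbb C^2$, close to $h$ on $K$, with
$$F(K)\subset B_7,\qquad F(M\setminus K^\circ)\cap L_2=\emptyset,\qquad F(bM)\cap B_9=\emptyset,\qquad F(a_j)=(0,9+j).$$
The function $F_2$ is nonconstant near each connected set $I_j\times[0,\delta]$. After moving the $a_j$ slightly, we have $dF_2(a_j)\ne0$, and the numbers $c_j=F_2(a_j)$ are distinct with $|c_j|>9$.

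We claim that $E_0=L_2\cup F(K)$ is polynomially convex. The curve $Y=F(M)\cap B_9^\circ$ is closed in $B_9^\circ$, and $F(K)$ is $\mathcal O(Y)$-convex. Hence $F(K)$ is polynomially convex. A point $z\in B_9^\circ\setminus(L_2\cup Y)$ is separated from $E_0$ by $up^\nu$ for large $\nu$, where $u\in\mathcal O(B_9^\circ)$ vanishes on $Y$, $u(z)=1$, and $p$ is a polynomial with $p(z)=1$ and $|p|<1$ on $L_2$. So $\widehat{E_0}\setminus E_0\subset Y$. The boundary of this set relative to $\widehat{E_0}$ lies in $Y\cap E_0=F(K)$. By Rossi's local maximum principle, $\widehat{E_0}\setminus E_0$ lies in the hull of $F(K)$, and is therefore empty. This proves the claim.

For small $\eta>0$ consider the shear
$$\psi(z)=\Big(z_1+\sum_j\frac{\eta}{z_2-c_j},\ z_2\Big).$$
It is injective on its domain and close to the identity on $E_0$. It restricts to an automorphism of the convex domain $\{|z_2|<9\}$, so $E=\psi(E_0)$ is polynomially convex. The map $F^*=\psi\circ F$ has finitely many poles in $I\times[0,\delta]$, and $1/F_1^*$ is a local coordinate at each $a_j$.

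Choose a curve $\tau_j$ over $I_j$ passing through $a_j$, such that $a_j$ is the only pole in the closed region $W_j$ between $I_j$ and $\tau_j$. To do so, follow $I_j$ closely and make one thin excursion to $a_j$. Near $a_j$, let $\tau_j$ be a straight segment in the coordinate $1/F_1^*$, on different lines for different $j$. Put $W=\bigcup W_j$.

The curves $F^*(\tau_j\setminus\{a_j\})$ satisfy the hypotheses of Lemma 4 for $E$ and $B_{3/2}$. Indeed, $F$ and $\psi$ are injective, $F(W)$ misses $L_2$, and $\tau_j$ meets $K$ only in its endpoints, where $|F^*|$ is close to $r>3/2$. Let $\Phi$ be given by that lemma and put
$$G=\Phi\circ\psi\circ F.$$
Then $G$ is close to $h$ on $K$, $|G|>3/2$ on $\tau_j\setminus\{a_j\}$, and $|G|\to\infty$ at $a_j$. The injective map $\Phi\circ\psi$ is close to the identity on $L_2$, so the image of $L_2$ contains $L_1$. Since $F(W)\cap L_2=\emptyset$, the map $G$ omits $L_1$ on $W$.

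**Step 3: cutting.** Consider the disjoint compact subsets
$$T_1=\{|G|\le3/2\},\qquad T_2=\{|G|\ge2\}\cup\{a_j\}$$
of $W_j$. The first misses $\tau_j$ and the second misses $I_j$. If $W_j$ is a disc, neither set separates the endpoints of $I_j$ in $W_j$, so by Janiszewski's theorem their union does not. If $W_j$ is an annulus, then $T_1\cup I_j$ and $T_2\cup\tau_j$ are disjoint, and a regular level set of a smooth function separating them contains an essential circle.

In either case there is a curve $\sigma_j\subset W_j$ over $I_j$ on which $3/2<|G|<2$. The region $W_j'\subset W_j$ between $I_j$ and $\sigma_j$ does not contain $a_j$. By the maximum principle, $|G|<2$ on $W_j'$. This proves (1).

**Step 4: gluing.** Define
$$T=h(\overline\Omega)\cup B_3,\qquad A_0=h(\overline\Omega)\setminus B_4^\circ,\qquad A_1=T\cap B_5.$$
Then $A_0\cup A_1=T$ and $C=A_0\cap A_1=h(C_0)$. The separation condition in (T4) holds, and $C\cap Z=\emptyset$.

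Since $B_3$ is $\mathcal O(X)$-convex, $T$ is a Stein compact by (T3). So is $A_1$, as an intersection of two Stein compacts. The sets $A_0$ and $C$ are compact subsets of the locally closed, irreducible, noncompact curve $h(\Omega_{(1/2)})$. Every open subset of this curve is Stein, so $A_0$ and $C$ are Stein compacts by Siu's theorem [S].

A holomorphic tubular neighbourhood of $h(K^\circ)$ gives an open set $\widetilde C\subset B_6$ containing $C$ and a holomorphic map $\pi:\widetilde C\to K^\circ$ with $\pi\circ h=\mathrm{id}$ near $C_0$. *None of these objects depends on $G$.* The map
$$\gamma=\mathrm{id}+(G-h)\circ\pi$$
is as close to the identity on $\widetilde C$ as desired, and $\gamma\circ h=G$ near $C_0$. Let $\alpha,\beta$ be given by (T4), preserving $k$-jets along $Z$. Define
$$h'=\begin{cases}\alpha\circ h&\text{near }P_0=\overline\Omega\setminus h^{-1}(B_4^\circ),\\[2pt] \beta\circ G&\text{near }P_1=\big(\overline\Omega\cap h^{-1}(B_5)\big)\cup W'.\end{cases}$$
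By (1), $G(P_1)$ lies in the fixed domain of $\beta$. We have $P_0\cap P_1=C_0$, and the two formulas agree near $C_0$. Thus $h'$ is holomorphic near $\overline\Omega\cup W'$ and close to $h$ on $\overline\Omega$.

Off $\Lambda$, the map $h'$ is an injective immersion on each $P_i$. It maps $P_1\setminus P_0$ into $B_{9/2}$ and $P_0\setminus P_1$ into $X\setminus B_{9/2}$. Hence it is injective off $\Lambda$ on $P_0\cup P_1$. The behaviour of $\alpha$ along $Z$, together with $h'(P_1)\subset B_6$, now shows that $h'$ is good.

The closure of $B_2\setminus L_1$ is a fixed compact set disjoint from $Q$. So, when $\beta$ is close to the identity, (1) gives $h'(W')\cap Q=\emptyset$ and $h'(\sigma_j)\cap B_1=\emptyset$. By approximation, $h'(b\Omega)\cap Q=\emptyset$ and $h'(b\Omega\setminus I)\cap B_1=\emptyset$. Finally, $\overline\Omega\cup W'$ has boundary $(b\Omega\setminus I)\cup\bigcup\sigma_j$. Rounding its finitely many corners slightly gives $\Omega'$. ∎

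## 5. Restoring the complex structure

The next lemma is a form of Schiffer's interior variation. It concentrates the change of complex structure in a prescribed disc, while mapping boundary exactly to boundary.

**Lemma 6.** *Let $\Omega\Subset S$ be a bordered Riemann surface containing $\Lambda$, and let $\Delta\subset\Omega\setminus\Lambda$ be a closed disc. Let $\Omega_\nu$ be $\delta_\nu$-perturbations of $\Omega$ with $\delta_\nu\to0$. Let $V\subset S$ be open, with $\Omega_\nu\cap V=\Omega\cap V$ for all $\nu$.*

*Then for large $\nu$ there are smooth injective immersions $\varphi_\nu:\overline\Omega\setminus\Delta\to\overline{\Omega}_\nu$, holomorphic in $\Omega\setminus\Delta$, such that:*

* *$\varphi_\nu(b\Omega)=b\Omega_\nu$;*
* *$\varphi_\nu$ has the same $k$-jets as the identity on $\Lambda$;*
* *$\varphi_\nu\to\mathrm{id}$ uniformly on compact subsets of $(\Omega\setminus\Delta)\cup(b\Omega\cap V)$.*

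*Proof.* **Collar coordinates.** Fix $t>0$ so small that the closure of $N=b\Omega\times(-t,0)$ misses $\Delta\cup\Lambda$. Put $N_\nu=\Omega_\nu\setminus\overline{\Omega_{(-t)}}$. Let $\zeta$ and $\zeta_\nu$ map each component of $N$ and $N_\nu$, respectively, conformally onto a round annulus centred at $0$. Normalize so that $b\Omega$ and $b\Omega_\nu$ correspond to the outer circle, of radius $1$. These maps extend to diffeomorphisms of the closed annuli.

By the maximum principle, the harmonic measure $\omega_\nu$ of $b\Omega_\nu$ in $N_\nu$ lies between the corresponding harmonic measures of $b\Omega\times(-t,\pm\delta_\nu)$, extended by $1$. On each component, $\log|\zeta_\nu|$ is the multiple of $\omega_\nu-1$ with conjugate period $2\pi$. It follows that
$$\sup_{N\cap N_\nu}\big|\log|\zeta_\nu|-\log|\zeta|\big|\to0.\tag{2}$$
After rotating the $\zeta_\nu$, the functions $u_\nu=\log(\zeta_\nu/\zeta)$ tend to $0$ locally uniformly on $N$. On $b\Omega\cap V$ we have $\operatorname{Re}u_\nu=0$. By (2) and Schwarz reflection, $\zeta_\nu\circ\zeta^{-1}$ extends to a fixed neighbourhood of each point of $\zeta(b\Omega\cap V)$ and converges there to the identity.

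**The gluing equation.** Choose $r_0<r_1<r_2<r_3<1$, with $r_0$ larger than all the inner radii of $N$. Choose a closed disc $\Delta'\subset\Delta^\circ$. Extend $\zeta$ by reflection into the double of $\overline\Omega$, and put
$$U_1=\Omega\setminus(\Delta'\cup\{|\zeta|\ge r_2\}),\qquad U_2=\{r_1<|\zeta|<1/r_1\},$$
$$U_{12}=\{r_1<|\zeta|<r_2\},\qquad U^*=\{r_0<|\zeta|<r_3\}.$$
Each of the last three sets contains one annulus for each boundary curve.

Let $\xi$ be a holomorphic vector field on $S$ with zeros of order $k+1$ on $\Lambda$ and no other zeros. For small $a\in H^\infty(U_1)$, let $\theta_a(x)$ be the point reached from $x$ by the flow of $\xi$ in complex time $a(x)$. Let $\mathcal B$ be the real Banach space of those $b\in H^\infty(U_2)$ with $\operatorname{Re}b=0$ on $\{|\zeta|=1\}$. The formula
$$\Psi(u,a,b)=\log\frac{\zeta\circ\theta_a}{\zeta}+u\circ\theta_a-b$$
defines a $\mathcal C^1$ map from a neighbourhood of $0$ in $H^\infty(U^*)\times H^\infty(U_1)\times\mathcal B$ to $H^\infty(U_{12})$, because $U_{12}\Subset U^*$. We have $\Psi(0)=0$, and its partial derivative in $(a,b)$ at $0$ is
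$$(a,b)\mapsto a\,\xi(\zeta)/\zeta-b.\tag{3}$$

We show that (3) is surjective. Let $w\in H^\infty(U_{12})$. Remove from the double an interior point $p$ of $\Delta'$ and its mirror image. The resulting open Riemann surface is covered by $U_1'=(U_1\cup\Delta')\setminus\{p\}$, its mirror image, and $U_2$. Consider the additive Cousin problem given by $w\,\zeta\partial_\zeta$ on $U_{12}$ and by the reflected field on the mirror image of $U_{12}$. It is solvable in the sheaf of holomorphic vector fields vanishing to order $k+1$ on $\Lambda$ and its mirror image. Averaging a solution with its reflection gives fields $v_1$ on $U_1'$ and $v_2$ on $U_2$, with $v_2$ invariant under reflection and
$$v_1-v_2=w\,\zeta\partial_\zeta\quad\text{on }U_{12}.$$
Write $v_1=a\xi$ and $v_2=b\,\zeta\partial_\zeta$. Invariance gives $\operatorname{Re}b=0$ on the unit circles. The displayed equation bounds $a$ near $|\zeta|=r_2$ and $b$ near $|\zeta|=r_1$. Hence $a\in H^\infty(U_1)$ and $b\in\mathcal B$, and (3) maps $(a,b)$ to $w$.

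By the Lyusternik–Graves theorem, the map $(u,a,b)\mapsto(u,\Psi(u,a,b))$ is open at $0$. Thus for large $\nu$ there are $a_\nu\to0$ and $b_\nu\to0$ with $\Psi(u_\nu,a_\nu,b_\nu)=0$. This gives
$$\zeta_\nu\circ\theta_{a_\nu}=\zeta e^{b_\nu}\quad\text{on }U_{12}.$$

**The maps.** Put
$$\varphi_\nu=\theta_{a_\nu}\ \text{ on }U_1\setminus\Delta,\qquad \varphi_\nu=\zeta_\nu^{-1}(\zeta e^{b_\nu})\ \text{ on }\{r_1<|\zeta|\le1\}.$$
The map $\zeta\mapsto\zeta e^{b_\nu}$ preserves the unit circle and is $\mathcal C^1$-close to the identity near it. So the second formula makes sense, and $\varphi_\nu(b\Omega)=b\Omega_\nu$. The jet condition follows from the choice of $\xi$. The convergence follows from the first part of the proof.

It remains to prove injectivity. Choose $r_1<s_1<s_2<r_2$. By the Cauchy estimates, for large $\nu$ the map $\varphi_\nu$ is an injective immersion on each of the sets
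$$\Omega\setminus(\Delta\cup\{|\zeta|>s_2\}),\qquad \{s_1\le|\zeta|\le1\}.$$
A point belonging only to the second set is mapped into $\{|\zeta_\nu|>(s_1+s_2)/2\}$. By (2), a point belonging only to the first set is not. Hence $\varphi_\nu$ is injective. ∎

**Proposition 7.** *Fix a standard chart and a compact set $Q\subset X$ with $Q\cap B_3$ polynomially convex. Let $h:\overline D\to X$ be admissible, and let $K\subset D$ be compact with $h^{-1}(Q)\subset K^\circ$. Then $h$ is a uniform limit on $K$ of admissible maps $g:\overline D\to X$ with $g^{-1}(Q)\subset K^\circ$ and $g(bD)\cap B_1=\emptyset$.*

*Proof.* Extend $h$ to a good holomorphic map on $S\supset\overline D$. The ball $B_3$ is $\mathcal O(X)$-convex and misses $h(\Lambda)\neq\emptyset$. By the maximum principle, some $x_0\in bD$ has $h(x_0)\notin B_3$. Choose a neighbourhood $V\Subset S$ of $x_0$ with $h(\overline V)\cap(B_3\cup Q)=\emptyset$.

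Enlarge $D$ near $x_0$ to a smoothly bounded domain $\Omega\supsetneq D$ with $\overline{\Omega\setminus D}\subset V$, and choose a closed disc $\Delta\subset\Omega\setminus\overline D$. Fix a thin collar of $b\Omega$. Proposition 5, with $\delta_\nu,\varepsilon_\nu\to0$, gives domains $\Omega_\nu$ and maps $h_\nu$, where $\Omega_\nu\cap V=\Omega\cap V$. Let $\varphi_\nu$ be given by Lemma 6, and put
$$g_\nu=h_\nu\circ\varphi_\nu|_{\overline D}.$$
These maps are good and converge to $h$ on $K$. They are admissible, since $\varphi_\nu$ realizes $\overline D$ as a smoothly bounded domain near which $h_\nu$ is holomorphic.

On $bD\cap b\Omega$, the map $g_\nu$ takes values in $h_\nu(b\Omega_\nu)$, which misses $B_1$. The set $J=\overline{bD\setminus b\Omega}$ is compact in $V$, and $\varphi_\nu\to\mathrm{id}$ on $J$. So for large $\nu$ we have $\varphi_\nu(J)\subset V\cap\overline\Omega$, where $h_\nu$ is close to $h$ and omits $B_1$. Thus $g_\nu(bD)\cap B_1=\emptyset$.

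For large $\nu$, the set $\overline\Omega_\nu\cap h_\nu^{-1}(Q)$ lies in a fixed compact subset of $K^\circ$, and hence in $\varphi_\nu(K^\circ)$. Since $\varphi_\nu$ is injective, $g_\nu^{-1}(Q)\subset K^\circ$. ∎

## 6. Proof of Theorem 1

We now apply Grauert's bump method, using a logarithmic pole to stay away from $Z$ as in [DF07, §6]. Critical points need no special treatment, because Proposition 7 only requires local polynomial convexity.

**Proposition 8.** *Let $P\subset\mathbb C^5$ be compact and polynomially convex, and put $Q=H^{-1}(P)$. Let $h:\overline D\to X$ be admissible, and let $K\subset D$ be compact with $h^{-1}(Q)\subset K^\circ$. For every $R>0$, the map $h$ is a uniform limit on $K$ of admissible maps $g$ with $g^{-1}(Q)\subset K^\circ$ and $|H\circ g|>R$ on $bD$.*

*Proof.* Increase $R$ so that $Q\subset Y:=\{|H|\le R\}$. Choose a smooth strongly plurisubharmonic function $w$ on $\mathbb C^5$ that is negative on $P$ and positive on $H(h(bD))$. The analytic set $H(Z)$ is the common zero set of finitely many entire functions $q_i$. For small $\eta>0$, the function
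$$u=w\circ H+\eta\log\sum_i|q_i\circ H|^2$$
is negative on $Q$ and positive on $h(bD)$. It is continuous with values in $[-\infty,\infty)$ and equals $-\infty$ exactly on $Z$. On $X\setminus Z$ it is smooth and strongly plurisubharmonic.

The set $Y\cap\{u\ge0\}$ is compact in $X\setminus Z$. Cover it by the interiors of the unit balls $B_1^1,\dots,B_1^m$ of finitely many standard charts. Choose smooth functions $\chi_j\ge0$, supported in these interiors, with $\sum\chi_j\ge1$ on $Y\cap\{u\ge0\}$. Fix $\kappa>0$ so small that all the functions
$$u_j=u-\kappa(\chi_1+\dots+\chi_j),\qquad 0\le j\le m,$$
are plurisubharmonic on $X\setminus Z$.

For $t\ge0$ put $Q_{t,j}=Y\cap\{u_j\le t\}$. These compact sets contain $Q$ and satisfy
$$Q_{t,j}\subset Q_{t,j-1}\cup B_1^j,\qquad Q_{t+\kappa,0}\subset Q_{t,m}.\tag{4}$$
In any standard chart, $Q_{t,j}\cap B_3$ is a compact sublevel set of a plurisubharmonic function on $B_8^\circ$. It is therefore polynomially convex.

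Suppose an admissible map $g$ satisfies $g^{-1}(Q)\subset K^\circ$ and $g(bD)\cap Q_{t,j-1}=\emptyset$. Choose a compact set $K'\subset D$ containing $K$ with $g^{-1}(Q_{t,j-1})\subset (K')^\circ$. Apply Proposition 7 to $Q_{t,j-1}$, $K'$ and the $j$-th chart. By (4), the new map sends $bD$ outside $Q_{t,j}$. It omits $Q$ outside $(K')^\circ$ by that proposition, and on $K'\setminus K^\circ$ by approximation.

Start with $h$, for which $h(bD)\cap Q_{0,0}=\emptyset$. Repeat this step for $j=1,\dots,m$, successively at the levels $t=0,\kappa,2\kappa,\dots$. Since $Q_{t,0}=Y$ for large $t$, finitely many steps suffice. ∎

*Proof of Theorem 1.* Start with $f_0$ from Lemma 3, a given compact set $K_0\subset D$, and $R_0=-1$. We construct admissible maps $f_j$, numbers $R_j\to\infty$, and compact sets $K_j$ exhausting $D$.

Suppose that $|H\circ f_{j-1}|>R_{j-1}$ on $bD$. Choose $K_j$, with $K_{j-1}\subset K_j^\circ$, so large that this inequality holds on $\overline D\setminus K_j^\circ$. Choose $R_j>R_{j-1}+2$ with $|H\circ f_{j-1}|<R_j-1$ on $\overline D$.

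The differential of $H$ is bounded with respect to $\mathfrak g$ on compact sets. So (T5) gives a compact set $\Gamma_j\subset\{R_j-1<|z|<R_j\}$ such that any path in $X$ whose $H$-image crosses this shell and avoids $\Gamma_j$ has $\mathfrak g$-length at least $1$. The disjoint union $\{|z|\le R_j-1\}\cup\Gamma_j$ is polynomially convex. By the Oka–Weil theorem, so is
$$P_j=\{|z|\le R_{j-1}\}\cup\Gamma_j.$$
For any sufficiently small $\varepsilon_j>0$, Proposition 8 applied to $P_j$ gives an admissible map $f_j$ with:

1. $d(f_j,f_{j-1})<\varepsilon_j$ on $K_j$;
2. $|H\circ f_j|>R_{j-1}$ on $\overline D\setminus K_j^\circ$;
3. $H(f_j(\overline D))\cap\Gamma_j=\emptyset$;
4. $|H\circ f_j|>R_j$ on $bD$.

On $K_j$, property 3 follows from property 1 and the choice of $R_j$. Property 4 continues the induction.

Once $K_{j+1}$ is chosen, there is $\eta_j>0$ such that every holomorphic map $g:D\to X$ with $d(g,f_j)\le\eta_j$ on $K_{j+1}$ satisfies:

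* (i) $|H\circ g|>R_{j-1}$ on $K_{j+1}\setminus K_j^\circ$;
* (ii) $H(g(K_{j+1}))\cap\Gamma_j=\emptyset$;
* (iii) $g$ is an injective immersion into $X\setminus Z$ on $K_j$ minus the open $1/j$-neighbourhood of $\Lambda$, for a fixed distance on $D$.

Choose the $\varepsilon_i$ successively so that $\sum_{i>j}\varepsilon_i\le\eta_j$ for all $j$, and so that $\sum_i\varepsilon_i$ is as small as desired. Then $f_j$ converges locally uniformly to a holomorphic map $g:D\to X$ satisfying (i)–(iii) for every $j$. This map is close to $f$ on $K_0$ and has the same $k$-jets as $f_0$ on $\Lambda\supset\Lambda_0$.

By (i), $|H\circ g|>R_{j-1}$ on $D\setminus K_j^\circ$ for every $j$. Hence $g$ is proper.

By (iii), $g$ is an injective immersion of $D\setminus\Lambda$ into $X\setminus Z$, while $g(\Lambda)\subset Z$. This proves (a). If $f$ is an embedding, so is $f_0$. Then $g$ is also injective on $\Lambda$ and, since $k\ge1$, immersive there. This proves (b).

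The map $H\circ g$ omits $\Gamma_j$ on $K_{j+1}$ by (ii), and outside $K_{j+1}$ because $|H\circ g|>R_j$ there. The image of a divergent path in $D$ crosses all but finitely many of the disjoint shells. Each crossing has $\mathfrak g$-length at least $1$, which proves (c).

Finally, we may take $K_0$ to be a deformation retract of $D$. Since $X$ is an absolute neighbourhood retract, close approximation on $K_0$ implies that $g$ is homotopic to $f|_D$. ∎
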